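\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem*{thmA}{Theorem A}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\pr}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title{Finite-time Singularity Formation on the Symmetry Axis for $H^s$ Solutions to the axi-symmetric $3D$ Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct an axi-symmetric solution of the unforced $3D$ Euler equations on $\R^3$ whose vorticity becomes infinite in finite time at a single point of the symmetry axis. The datum is smooth away from that point and lies in $H^s$ for some $s>5/2$, a class in which all flows without swirl are global. At the singular point the vorticity is axial and of size $(T-t)^{-2}$. A rigidly rotating core is compressed by inertial waves at successively smaller scales, and a slight oscillation of the core amplifies the later waves by parametric resonance. We first build this motion for a reduced system of ODEs, and then control the remainder in a Gevrey space whose radius depends on the scale.
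\end{abstract}

\tableofcontents

\section{Introduction}

Elgindi and Jeong \cite{EJ} proved that finite-energy strong solutions of the axi-symmetric Euler equations can become singular on a circle away from the axis, where the equations resemble the $2D$ Boussinesq system. At the end of their paper they raise the possibility that the equations have a regularizing mechanism \emph{at} the axis. We show that in $H^s(\R^3)$, with $s$ slightly above $5/2$, no such mechanism prevents blow-up.

\subsection{The $3D$ Euler Equations}
We consider
\begin{equation}\label{E}
\pr_tu+u\cdot\nabla u+\nabla p=0,\qquad \operatorname{div}u=0\qquad\text{on }\R^3,
\end{equation}
and write $\omega=\nabla\times u$. For $s>5/2$, a divergence-free datum in $H^s$ generates a unique solution in $C([0,T);H^s)$, which continues as long as $\int\|\omega\|_{L^\infty}dt$ is finite \cite{BKM,KP}. An axi-symmetric solution $u=u^re_r+u^\theta e_\theta+u^ze_z$ in this class is global if its swirl $u^\theta$ vanishes \cite{SY}. This leads to the following question.

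\medskip
\noindent{\bf Axis Problem:} \emph{Can an axi-symmetric solution in $H^s(\R^3)$, $s>5/2$, form its first singularity on the axis?}

\subsection{Previous Works}

\subsubsection{Singularities away from the axis}
After \cite{EJ}, Chen and Hou \cite{CH} gave a computer-assisted proof of blow-up from smooth data on the wall of a cylinder. Elgindi and Pasqualotto \cite{EP} used the Taylor--Couette instability to produce a singular circle in $\R^3$, from $C^{1,\alpha}$ data that are smooth in the angle around that circle. Blow-up from smooth data without boundary was obtained, for flows that are not axi-symmetric, by OpenAI \cite{O} and by Alp\"oge, Buckmaster and Coiculescu \cite{ABC}. Shao, Wei and Zhang \cite{SWZ} then obtained it for axi-symmetric flows, again on a circle of positive radius.

\subsubsection{Singularities on the axis}
Elgindi \cite{E} constructed singular $C^{1,\alpha}$ solutions without swirl, and C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ} gave a construction by layers. The full range $\alpha<1/3$ is now known \cite{Sh,C,SWZZ,BC}. These results rest on a mechanism that works without swirl, so by \cite{SY} it is unavailable in $H^s$ with $s>5/2$. Elgindi \cite{E} asked for a blow-up that is smooth in the angular variable. In \cite{EP}, the work closest to ours, the authors explain why their answer does not carry over to the axis: the centrifugal instability needs the swirl to decrease outwards, while near the axis it must increase. Numerical evidence for a singularity on the axis was reported by Hou \cite{H}.

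\subsubsection{Sources of the method}
The use of many weak scales, each of which sees the larger ones as a linear flow, comes from \cite{E,CMZ}. Instabilities drive the singularities of \cite{EP,O}, and in \cite{O} exponential amplification pays for the regularity of the datum. Plane waves on linear flows go back to Kelvin; see \cite{CC}. The instability we use, that of rigid rotation under an oscillating axial strain, was found by Mansour and Lundgren \cite{ML}. The correctors in Section \ref{ss:corr} follow Grenier \cite{G}.

\subsection{Main Result}

\begin{thmA}[Singularity formation on the axis]
There exist $\alpha>0$, $T>0$ and a divergence-free axi-symmetric field
$$u_0\in H^{5/2+\alpha}(\R^3)\cap C^\infty(\R^3\setminus\{0\})$$
whose solution $u\in C([0,T);H^{5/2+\alpha})$ of \eqref{E} has the following properties.
\begin{enumerate}
\item The vector $\omega(t,0)$ is parallel to the axis, and $1\le (T-t)^2|\omega(t,0)|\le3$ for $0\le t<T$.
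\item For every $\delta>0$, the vorticity is bounded on $[0,T)\times\{|x|\ge\delta\}$.
\end{enumerate}
Moreover, $|\nabla^m(\omega_0(x)-\omega_0(0))|\le C_m|x|^{2\alpha-m}$ for $0<|x|\le1$ and all $m\ge0$.
\end{thmA}

\begin{remark}
The swirl causes this singularity, since deleting $u_0^\theta$ gives a global solution by \cite{SY}. The last assertion shows that the datum is infinitely smooth in the angular variables at the singular point. We know of no earlier example of blow-up on the axis from $H^s$ data with $s>5/2$. The proof uses no computer assistance.
\end{remark}

\subsection{Disclaimer}
The exponent $\alpha$ is small, and we do not obtain data that are $C^\infty$ at the origin. We also do not settle the specific one-dimensional system, for homogeneous flows outside a cone, through which \cite{EJ} phrase their question.

\subsection*{Organization of the paper}
Section \ref{s:pre} fixes the unknowns and spaces, and Section \ref{s:heur} describes the mechanism. In Section \ref{s:red} we prove blow-up for the reduced system, allowing for small errors. Sections \ref{s:ell} and \ref{s:tr} contain elliptic and transport estimates. Theorem A is proved in Section \ref{s:proof}.

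\section{Preliminaries}\label{s:pre}

We put the singular time at $t=0$, work on $[t_0,0)$, and use the clock $\tau=-1/t\in[\tau_0,\infty)$. We write $x_+=\max(x,0)$, $x_-=\min(x,0)$ and $\br x=(1+|x|^2)^{1/2}$. Five parameters are fixed in this order: $\eps$ small, $\tau_0$ large, $M$ large, $\rho_0$ small, and $\eta$ small with $1/\eta\in\mathbb N$. Until Section \ref{ss:end}, no implicit constant depends on $\eta$.

As in \cite{HL}, let $\Omega=u^\theta/r$, $J=\pr_z\Omega$ and $q=\omega^\theta/r$. We regard them as functions of $x=(x_h,z)\in\R^4\times\R$, with $r=|x_h|$ and $R=|x|$. We take $\Omega$ even and $J,q$ odd in $z$. With $X=r\pr_r$ and $Y=z\pr_z$, the axi-symmetric equations are
\begin{gather}
D\Omega=-2b\Omega,\qquad DJ=(Xb)J-(2\Omega+X\Omega)\pr_zb,\qquad Dq=2\Omega J,\label{sys}\\
D=\pr_t+bX+aY,\qquad b=-\chi-Y\chi,\qquad a=2\chi+X\chi,\label{D}
\end{gather}
where $\chi=\psi/z$ and $-\Delta\psi=q$ in $\R^5$. Here $u^r=rb$ and $u^z=za$. We write $\chi[q]$ and $b[q]$ for these functions, normalized to vanish at infinity. For any function $\chi$, the flow of \eqref{D} preserves $r\,dr\,dz$.

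Fix $\gamma=10^{-3}$, $p=10^4$ and $M_n=n!^{1+\gamma/4}(n+1)^{-10}$. The symbol $\pr^n$ denotes any product of $n$ factors $X$ or $Y$.

\begin{definition}
A weight $W=W(R)>0$ is \emph{slow} if $|R\pr_RW|\le2\gamma W$. Set
$$\|f\|_\cY=\sup_{\varrho>0}\Big(\int_{\varrho<R<2\varrho}\big(|z|^{1-\gamma}R^\gamma|f|\big)^p\frac{dx}{R^5}\Big)^{1/p}.$$
Given a radius $\rho=\rho(R)$, set
$$|f|_{\cY,W}=\sup_n\frac{\|\rho^n\pr^nf/W\|_\cY}{M_n},\qquad |F|_{\infty,W}=\sup_n\frac{\|\rho^n\pr^nF/W\|_{L^\infty}}{M_n(n+1)^{-\gamma/4}}.$$
For time-dependent functions we also take the supremum in $t$. A function is $\cO(W)$ if its norm is bounded for some constant radius, uniformly in $\eta$. We use the first norm for functions odd in $z$ and the second for even ones.
\end{definition}

The norm $\|f/W\|_\cY$ is equivalent to $\sup_\varrho\|w_\varrho f\|_{L^p(\R^5)}$, where
$$w_\varrho=|z|^{1-\gamma}R^{\gamma-5/p}e^{-\gamma|\log(R/\varrho)|}/W.$$
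For slow $W$, the weights $w_\varrho^p$ lie uniformly in the Muckenhoupt class $A_p$, since $\gamma p>1$. Hence a smooth $0$-homogeneous Fourier multiplier is bounded in this norm, in terms of finitely many derivatives of its symbol \cite{CF}.

\begin{lemma}[Product rule]\label{l:prod}
For $|c|,|d|\le2$,
\begin{align*}
\sum_{k=0}^n\binom nkM_kM_{n-k}(k+1)^c(n-k+1)^d&\lesssim M_n\big((n+1)^c+(n+1)^d\big),\\
\sum_{k=1}^n\binom nkM_kM_{n-k+1}\,k^c(n-k+1)^d&\lesssim M_n\big((n+1)^c+(n+1)^{1+d}\big).
\end{align*}
\end{lemma}
\begin{proof}
After division by $n!^{1+\gamma/4}$, the binomials and factorials contribute at most $1$ in the first sum and at most $n-k+1$ in the second. Split each sum at $k=n/2$.
\end{proof}

\section{A heuristic blow-up proof}\label{s:heur}

Any function $\Lambda(t)$, which we call a \emph{history}, gives a linear solution of \eqref{sys}:
$$\Omega=\Omega_\Lambda:=e^{-2\Lambda},\qquad b=\pr_t\Lambda,\qquad a=-2\pr_t\Lambda,\qquad J=q=0.$$
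Its material derivative $D_\Lambda$ annihilates the coordinates
$$\tilde x=\ell^{-1}\big((\Omega_\Lambda/\Omega_*)^{1/2}x_h,\ (\Omega_*/\Omega_\Lambda)z\big),$$
where $\ell,\Omega_*>0$ are constants. A plane wave $e^{ik\cdot\tilde x}$ has the direction parameter $\sigma=|k_h|^2/(k_z^2\Omega_*^3)$, and its amplitudes obey
\begin{equation}\label{K}
\pr_th=2\Omega_\Lambda g,\qquad \pr_tg=-\frac{2\Omega_\Lambda h}{1+\sigma\Omega_\Lambda^3}.
\end{equation}

Let $(h_\sigma,g_\sigma)$ solve \eqref{K}, and let $P$ be a real density with compact support in $(0,\infty)$. All densities will be of Gevrey class $1+\gamma/4$. Using a fixed Gevrey bump in $|k|$, lift $P\,d\sigma$ to an $O(4)\times O(1)$-invariant measure $\mathfrak m$ on $\R^5$. The associated \emph{layer} is
\begin{equation}\label{layer}
l=-2\int g_\sigma\cos(k\cdot\tilde x)\,d\mathfrak m,\qquad q=\frac{2\Omega_*}{\ell}\int h_\sigma k_z\sin(k\cdot\tilde x)\,d\mathfrak m.
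\end{equation}
A direct computation gives $b[q]=\int\pr_tg_\sigma\cos(k\cdot\tilde x)\,d\mathfrak m$ and
\begin{equation}\label{lin}
D_\Lambda l=-2b[q],\qquad D_\Lambda q=2\Omega_\Lambda^2\pr_zl.
\end{equation}
This is the linearization of \eqref{sys}, with $l$ the perturbation of $\log\Omega$. Near the origin, $\eta$ times the layer changes the history by $\eta g$, where $g=\int g_\sigma P\,d\sigma$ is the \emph{signature} of the layer. A sum of two such layers is also called a layer.

These formulas are exact; the rest of this section is only motivation. Placing one layer at each scale $\ell=e^{-i}$ leads to the \emph{reduced system} $\Lambda_{i+1}=\Lambda_i+\eta g_i$, where $g_i$ is a signature over $\Lambda_i$. We want $\Omega_{\Lambda_i}$ to approach roughly $t^{-2}$. For the datum to lie in $H^{5/2+\alpha}$, layer $i$ must start with size about $e^{-\alpha i}$, so it has to be amplified. We arrange this by making the limiting history oscillate with amplitude $\eps$. Suitable waves then grow like $e^{\eps\tau}$. Layer $i$ is used when $\tau\approx\eta i$, and this gives $\alpha\approx\eps\eta$.

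The oscillation would also amplify errors at scales already used. We therefore let the fluid at each used scale fly outwards with constant radial speed, so that it turns through only a bounded further angle. Thus there is a front, moving to smaller scales, with a rotating core inside and an expanding flow outside. The used layers flatten into strong shear layers, which is why we need Gevrey estimates.

\section{Blow-up for the reduced system}\label{s:red}

\subsection{Parametric resonance}
Let $B=32$. Let $0\le\phi_1\le1$ be smooth, equal to $1$ on $[B^{-1},B]$ and supported in $(B^{-2},B^2)$. Put
$$\sigma_m=B^{-6m},\qquad \mu_m=(1+\sigma_m\tau^6)^{-1/2},\qquad \frac{d\vartheta_m}{d\tau}=4\mu_m,$$
$$\Pi=\sum_m\frac{\phi_1(\tau/B^m)\cos\vartheta_m}{3\mu_m(1-\mu_m^2)},\qquad \Lambda_*=-\log\tau+\eps\Pi.$$
At any time at most four terms are present. Their frequencies are separated from each other and from zero by an absolute constant.

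\begin{lemma}\label{l:res}
There is $c>0$ such that the following holds for small $\eps$ and large $\tau_0$. Let $\tau_0\le s\le\infty$, and suppose that $|\Lambda-\Lambda_*|\le\eps^{7/6}+e^{\tau-s}$ for $\tau_0/B\le\tau\le s$.
\begin{enumerate}
\item Between times $\tau'\le\tau$ in this range, the propagator of \eqref{K} and its inverse are bounded by $C_\eps e^{1.2\eps(\tau-\tau')}$. This holds for all complex $\sigma$ with $|\arg\sigma|\le2c\eps$, or $|\sigma|\tau^6\le c\eps$, or $|\sigma|\tau'^6\ge(c\eps)^{-2}$.
\item If $B^m\le s<B^{m+1}$ and $|\sigma/\sigma_m-1|<c\eps$, there is a nonzero solution with $|h_\sigma|+|g_\sigma|\le C_\eps e^{0.8\eps(\tau-s)}$ in this range. It is holomorphic in $\sigma$, real for real $\sigma$, and continuous in $\Lambda\in C^0$. Its size at $\tau=s$ is at least $1/C_\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
The times $\tau\ge s':=s-2\log(1/\eps)$ only affect $C_\eps$. For earlier times and $\sigma\ge0$, put $\mu=(1+\sigma\tau^6)^{-1/2}$ and $Z=\mu h+ig$. Expanding \eqref{K} gives
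$$\frac{dZ}{d\tau}=-2i\mu\big(1+(1-3\mu^2)\eps\Pi\big)Z-6i\mu(1-\mu^2)\eps\Pi\,\overline Z+O(\eps^{7/6}|Z|).$$
For the complex $\sigma$ in (1), the system for $(\mu h,g)\in\mathbb C^2$ differs by $O(c\eps)$ from the one for $|\sigma|$.

Write $V=e^{i\vartheta/2}Z$ with $d\vartheta/d\tau=4\mu$, and integrate over a step of length $L=\eps^{-1/4}$. Integration by parts shows that all oscillatory terms contribute $O(\eps)$, except possibly one with phase $\vartheta-\vartheta_m$. If $d=|\mu-\mu_m|$, that term contributes at most $\eps(1+Cd)\min(L,C/d)+C\eps\le\eps L+C\eps$. So one step, in either direction, has norm at most $1+(1+Cc+o(1))\eps L$ as $\eps\to0$. This bounds $\mu h$ and $g$. Integrating the equation for $h$ then gives (1).

For (2), take $\vartheta=\vartheta_m$ on $[s/B,s']$, where $\phi_1(\tau/B^m)=1$. One step is
$$V\mapsto V-i\eps L\overline V+(O(c)+o(1))\eps L|V|.$$
The map $V\mapsto-i\overline V$ is a reflection of $\R^2$. Let $V_\pm$ be the coordinates along its eigenlines, complexified when $\sigma$ is complex. Each step preserves the cone $|V_-|\le|V_+|$ and multiplies $|V_+|$ there by at least $e^{0.9\eps L}$. Take the solution with $V_-=0$ at $s/B$, normalized by $V_+=1$ at $s'$. Before $s/B$ use (1). Since $B\ge21$, the rate $0.8\eps$ survives.
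\end{proof}

\subsection{Controlling an expanding history}
For a front at $\tau=s$ we use the variables
$$\xi=s^2t+s=s(\tau-s)/\tau,\qquad y=\Lambda+\log s,\qquad \varsigma=\sigma s^6.$$
In the rest of this section a prime means $d/d\xi$. Note that $t<0$ means $\xi<s$, and that $-C\br{\tau-s}^2\le\xi\le\tau-s$ for $1\le\tau\le s$. System \eqref{K} becomes
\begin{equation}\label{K2}
h'=2e^{-2y}g,\qquad g'=-2e^{-2y}f,\qquad f=\frac h{1+\varsigma e^{-6y}}.
\end{equation}
Let $\cP$ be the Banach space of continuous $f$ on $\R$ such that $\br\xi^3f\to0$ at $-\infty$ and $\xi^{1/20}(f-f(\infty))\to0$ at $+\infty$, with the weighted supremum norm. Given $\xi_0$, let $\cP_+$ consist of those $f\in\cP$ that vanish for $\xi\le\xi_0$.

\begin{lemma}\label{l:jump}
Let $y$ be Lipschitz on $[\xi_0,\infty)$, with $e^y\approx\br\xi$ and $y'\approx\br\xi^{-1}$. Consider solutions of \eqref{K2} whose data at $\xi_0$ are holomorphic in $\varsigma$ near $I=(-\infty,-e^{6y(\xi_0)})$. Assume that on $I$ these data are real and nonzero, with $gh\ge0$. Then for $P\in C_c(I)$ the limit
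$$\lim_{\theta\downarrow0}\int P(\varsigma)\operatorname{Im}f_{\varsigma+i\theta}\,d\varsigma$$
exists in the norm of $\cP$ restricted to $[\xi_0,\infty)$. These limits are dense in a closed hyperplane of $\cP_+$. On any interval $[\xi_0,\xi_2]$, they are dense among continuous functions vanishing at $\xi_0$.
\end{lemma}
\begin{proof}
Use $\upsilon=e^{6y}$ as the variable, and write the parameter as $\varsigma=-\upsilon_1+i\theta$. Then
$$h_\upsilon=cg,\qquad g_\upsilon=-cf,\qquad f=\frac{\upsilon h}{\upsilon+\varsigma},\qquad c=2e^{-2y}\frac{d\xi}{d\upsilon}\in L^\infty_{loc}.$$
Let $\upsilon_0=e^{6y(\xi_0)}$, and fix $\upsilon_2$ beyond the range of $\upsilon_1$. Put $\Theta=\int_{\upsilon_0}^{\upsilon_2}c\upsilon(\upsilon+\varsigma)^{-1}d\upsilon$. As $\theta\downarrow0$, this Cauchy integral converges in $L^2(d\upsilon_1)$, and its limit has imaginary part $-\pi c(\upsilon_1)\upsilon_1$.

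Let $L$ be the primitive of the integrand that vanishes at $\upsilon_0$ when $\upsilon<\upsilon_1$, and at $\upsilon_2$ when $\upsilon>\upsilon_1$. Then $|L|\lesssim1+|\log|\upsilon-\upsilon_1||$, and $L$ converges in $L^2(d\upsilon)$ at rate $\theta^{1/4}$. With $\tilde g=g+Lh$ we have
$$h_\upsilon=c(\tilde g-Lh),\qquad \tilde g_\upsilon=cL(\tilde g-Lh),$$
and $\tilde g$ jumps by $-\Theta h$ at $\upsilon_1$. The coefficients are integrable, so
$$h(\upsilon_1)=h_0(\upsilon_1)+O(\theta^{1/4}),\qquad |h(\upsilon)-h(\upsilon_1)|\lesssim(1+|\Theta|)|\upsilon-\upsilon_1|^{3/4},$$
with $h_0$ real and continuous. Moreover $h_0\ne0$. Indeed, for $\theta=0$ the product $gh$ is strictly increasing before $\upsilon_1$, whereas $h_0(\upsilon_1)=0$ would force $gh\to0$ there.

It follows that
$$\operatorname{Im}f=\upsilon\operatorname{Im}\frac{h(\upsilon_1)}{\upsilon-\upsilon_1+i\theta}+O\big((1+|\Theta|)|\upsilon-\upsilon_1|^{-1/4}\big).$$
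After integration against $P$, both terms converge uniformly on $[\upsilon_0,\upsilon_2]$; for the second use Cauchy--Schwarz. Beyond $\upsilon_2$ the equation is regular and $f'=O(\xi^{-2})$, so the convergence holds in $\cP$. The first term tends to $\tilde P(\xi)=-\pi\upsilon h_0(\upsilon)P(-\upsilon)$, which is an arbitrary element of $C_c(\xi_0,\infty)$. The whole limit is
$$\tilde P(\xi)+\int_{\xi_0}^\xi k(\xi,\xi_1)\tilde P(\xi_1)\,d\xi_1.$$
Here $k(\cdot,\xi_1)$ is the function $f$ for $\varsigma=-e^{6y(\xi_1)}$ and the data $h(\xi_1)=0$, $g(\xi_1)=-2e^{-2y(\xi_1)}$.

For this solution the denominator of $f$ is at least a constant times $\min(1,(\xi-\xi_1)/\br{\xi_1})$. Hence $|f(\xi)|\lesssim\br{\xi_1}^{-1}\sup_{[\xi_1,\xi]}|g|$. Gronwall's inequality gives
$$|k|\lesssim\br{\xi_1}^{-3},\qquad |k(\xi,\xi_1)-k(\infty,\xi_1)|\lesssim\br{\xi_1}^{-2}\br\xi^{-1}.$$
The Volterra operator with kernel $k$ thus maps bounded functions into $\cP_+$, and the identity plus this operator is invertible on $\cP_+$. It is also invertible on bounded intervals. Finally, the closure of $C_c(\xi_0,\infty)$ in $\cP_+$ is the hyperplane $\{f(\infty)=0\}$.
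\end{proof}

\subsection{The front}
Fix smooth functions $\nu_0,\nu_1,\phi_0$ as follows:
\begin{itemize}
\item $\nu_0'>0$, with $\nu_0=e^\xi$ for $\xi\le0$ and $\nu_0=\log(\sqrt2\,\xi)$ for $\xi\ge2$;
\item $\nu_1\ge0$, with $\nu_1=0$ for $\xi\le0$ and $\nu_1=1$ for $\xi\ge2$;
\item $\phi_0=1$ for $\xi\le1$ and $\phi_0=0$ for $\xi\ge2$.
\end{itemize}
With $\nu=\nu_0+\lambda\nu_1$, the model history is
$$N_{s,\lambda}=-\log s+\nu(\xi)+\phi_0(\xi)(\Lambda_*+\log s).$$
The parameter $\lambda$ will make up for the one direction missing in Lemma \ref{l:jump}.

\begin{definition}
Let $\Lambda$ be Lipschitz on $[t_0,0]$, $s\ge\tau_0$ and $w=\Lambda-N_{s,\lambda}$. The triple $(\Lambda,s,\lambda)$ is \emph{admissible} if
$$|\lambda|\le\eps^{1/2},\qquad |w|+|w'|\le\eps^{7/6}\ \ (\xi\le5),\qquad |w'|\le\eps^{7/6}\xi^{-21/20}\ \ (\xi\ge3).$$
We extend $w$ by a constant before $t_0$, so that Lemma \ref{l:res} applies.
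\end{definition}

To an admissible triple we attach a desired signature $G$. Put $G_0=-\nu'-\eps\phi_0'\Pi+v\nu_1$, where $v$ is a bounded number chosen below. For $\xi\le5$ we have, together with one derivative,
\begin{equation}\label{dN}
N_{s+\eta,\lambda+\eta v}-N_{s,\lambda}=\eta G_0+O\big(\eta(\eta+s^{-1})\br\xi^{-2}\big).
\end{equation}
Let $M_0$ be a large absolute constant, and define $G$ as follows.
\begin{itemize}
\item For $\xi\le2$, $G=G_0$.
\item For $\xi\ge3$, $e^{2y}G'$ is constant, and $G=G_0-M_0w$ at $\xi=3$ and $\xi=4$.
\item On $[2,3]$, $G-G_0$ is $1-\phi_0(\xi-1)$ times the affine function that makes $G$ of class $C^1$.
\end{itemize}
The number $v$ is determined by
\begin{equation}\label{con}
e^{2y}G'\big|_{\xi\ge3}+4\int_{|\xi|<\sqrt s}e^{-2y}G\,d\xi=0.
\end{equation}
Up to $O(\eps(1+|v|))$, the left side equals $2e^{2\lambda}-2+4v\int e^{-2\nu}\nu_1$. Hence
\begin{equation}\label{v}
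v=-c(\lambda)\lambda+O(\eps),\qquad c(\lambda)\approx1.
\end{equation}
We measure errors by
$$\|F\|=\sup_{\xi\le5}\br\xi^2(|F|+|F'|)+\sup_{3\le\xi<s}\xi^{1/20}\osc_{[\xi,s)}(e^{2y}F'),$$
and we put $\delta=\eps^{5/4}$.

\begin{lemma}\label{l:ctrl}
For small $\eps$ there is a finite set of densities in the variable $\sigma/\sigma_m$, supported in $|\sigma/\sigma_m-1|<c\eps/2$, with the following property. If $\tau_0$ is large, then for every admissible triple one of these densities, applied to the solutions in Lemma \ref{l:res}(2), gives $\|g-G\|\le\delta$.
\end{lemma}
\begin{proof}
Enumerate a countable dense set of densities. If the lemma fails, then for each $n$ there is an admissible triple with $s\ge n$ for which the first $n$ densities fail. Along a subsequence, $\lambda$ and $\sigma_ms^6$ converge, and $y$, $G$ and the solutions in Lemma \ref{l:res}(2) converge locally uniformly. The limiting solutions are nonzero, holomorphic in a disc about a positive $\varsigma$, and decay exponentially at $-\infty$. The tails in $\|\cdot\|$ are uniformly small, by Lemma \ref{l:res}(2) on the left and by $f'=O(\xi^{-2})$ on the right. It therefore suffices to approximate the limit $G$ to within less than $\delta$.

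Let $e^{\xi_0}=\eps^{2/3}$. The limit $y$ satisfies the hypotheses of Lemma \ref{l:jump}, and $y\le y(\xi_0)$ on $(-\infty,\xi_0]$. Identify $f\in\cP$ with $g=-2\int_{-\infty}^\xi e^{-2y}f$. Let $\mathcal S\subset\cP$ be the closed span of the limiting solutions with $\varsigma$ in the allowed real interval.

System \eqref{K2} reads $(e^{2y}(1+\varsigma e^{-6y})g')'+4e^{-2y}g=0$. Its form is coercive on $H^1(-\infty,\xi_0)$ when $\varsigma\notin\R$: the imaginary part controls $g'$, and the real part then controls $g$. It is also coercive when $\varsigma\in I$, since both terms have the same sign. Coercivity survives conjugation by a small exponential weight. By Lax--Milgram, for these $\varsigma$ there is a solution $g_\varsigma$ with $g_\varsigma(\xi_0)=e^{\xi_0}$ that decays exponentially at $-\infty$ and is holomorphic in $\varsigma$.

Decaying solutions are unique up to a factor. So, by analytic continuation, a functional annihilating $\mathcal S$ annihilates $g_\varsigma$ for all $\varsigma\notin\R$. The real and imaginary parts of these $g_\varsigma$ therefore lie in $\mathcal S$. For $\varsigma\in I$, the product $gh$ increases from $0$ on $(-\infty,\xi_0]$. Lemma \ref{l:jump} now shows that $\mathcal S$ contains a closed hyperplane of $\cP_+$. The continuous functional
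$$\mathcal C(f)=f(\infty)-2\int e^{-2y}g\,d\xi$$
vanishes on $\mathcal S$ by \eqref{K2}, but not on $\cP_+$. Hence $\mathcal S\supset\cP_+\cap\ker\mathcal C$. Also $\mathcal C(G)=0$, by \eqref{con}.

For $\xi\le\xi_0+2$ we have $G=-e^\xi$ and $y=O(\eps^{2/3})$. With $\varsigma=-5$, system \eqref{K2} is there an $O(\eps^{2/3})$ perturbation of $h'=2g$, $g'=h/2$. Thus $g_{-5}'/g_{-5}=1+O(\eps^{2/3})$. Let $\phi=\phi_0(\cdot-\xi_0)$, and define $\tilde G$ as $G+\phi(e^\xi-g_{-5})$ plus the multiple of a fixed bump in $(0,1)$ that makes $\mathcal C(\tilde G)=0$. Then
$$\|\tilde G-G\|\lesssim\eps^{4/3}\log^2(1/\eps)\ll\delta.$$
The function $\tilde G+g_{-5+i\theta}-\phi(g_{-5+i\theta}-g_{-5})$ vanishes for $\xi\le\xi_0$, and $\mathcal C$ of it tends to $0$ with $\theta$. So its distance to $\mathcal S+i\mathcal S$ tends to $0$. This gives $\tilde G\in\mathcal S$.
\end{proof}

\subsection{The reduced system with errors}
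For an integer $i_0=i_0(\eta)$ fixed below, put $s_i=\tau_0+\eta(i-i_0)_+$. Let $\xi_i$ be the variable $\xi$ for $s=s_i$, and let $Q_i=e^{0.8\eps(\tau-s_i)_-}$. We allow arbitrary measurable errors $\pi=(\pi_i(t))_{i\ge0}$ with
\begin{equation}\label{pi}
|\pi_i|\le\eta^{1/4}Q_i\quad(i\ge0),\qquad \osc_{\xi_i\ge\xi}\pi_i\le\eta^{1/4}\xi^{-1/20}\quad(\xi\ge1,\ i\ge i_0).
\end{equation}
Writing $\Omega_i=e^{-2\Lambda_i}$, consider
\begin{equation}\label{red}
\Omega_0=\eta^2,\qquad\Lambda_{i+1}=\Lambda_i+\eta(g_i+e_i),\qquad e_i(t_0)=0,\qquad \pr_te_i=\begin{cases}\pi_i,&i<i_0,\\ \Omega_i\pi_i,&i\ge i_0.\end{cases}
\end{equation}
Let $\Omega_{*,i}$ be the value of $\Omega_i$ at $\tau=s_i$.

\begin{proposition}\label{p:red}
For each $\pi$ satisfying \eqref{pi} one can choose layers over $\Lambda_i$, with signatures $g_i$, so that the following holds. The constants depend only on $\eps$ and $\tau_0$.
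\begin{enumerate}
\item In the variable $\sigma\Omega_{*,i}^3$, the densities are uniformly Gevrey and supported in a fixed compact subset of $(0,\infty)$. The amplitudes are holomorphic and $O(Q_i)$ within a fixed distance of these supports.
\item For $i\le i_0$ we have $\Omega_i+|\pr_t\Lambda_i|\lesssim1$. For $i\ge i_0$, the triple $(\Lambda_i,s_i,\lambda_i)$ is admissible for some $\lambda_i$.
\item The limit $\Lambda_\infty=\lim\Lambda_i$ satisfies $|\Lambda_\infty-\Lambda_*|\le\eps^{7/6}$ and $|\pr_t\Lambda_\infty|\lesssim\tau^2$. For $i\ge i_0$ and $\tau\le s_i$,
$$|\Lambda_i-\Lambda_\infty|+\tau^{-2}|\pr_t(\Lambda_i-\Lambda_\infty)|\lesssim Q_i.$$
\item Each density, and each $\Lambda_i\in C^0$, depends continuously on $\pi$ in the product weak-$*$ topology.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: Starting from rest.} As long as $\eta^2e^{\eta i}\le1$, use the data $(h,g)=(-1,-\frac12)$ at $t_0$ and a fixed probability density in $\sigma\Omega_{*,i}^3\in[1,2]$. Then $\Omega_{*,i}=\eta^2e^{\eta i}$. Since $|t_0|$ is small, induction gives $\pr_tg_i\approx\Omega_{*,i}$ and $|\pr_t\Lambda_i|\lesssim1$. The errors sum to $O(\eta^{1/4}\log(1/\eta))$ in the Lipschitz norm. Apart from these errors, we arrive at a history $\Lambda^\circ$ that is bounded in $C^2$ and has $\pr_t\Lambda^\circ\gtrsim1$.

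\emph{Step 2: Forming the front.} The function $N_{\tau_0,0}$ also has a positive derivative on $[t_0,0]$. Take $1/\eta$ further steps, with signatures close in $C^1$ to $N_{\tau_0,0}-\Lambda^\circ$. To see that this is possible, note that the intermediate histories lie in a set $\{|\Lambda|\le C,\ 1/C\le\pr_t\Lambda\le C\}$, which is compact in $C^0$. Over such a history, use the data $(1,0)$ and $(0,1)$ at $t_0$, with $\varsigma\in[1,2]$. By analytic continuation and Lemma \ref{l:jump}, applied after extending $y$ to the right, the $C^1$ closure of the signatures contains every function with zero value and slope at $t_0$. The two families of data supply the remaining two dimensions. By compactness, finitely many densities suffice for any given accuracy.

Let $i_0$ be the index reached, and put $\lambda_{i_0}=0$. We choose the accuracy so that $\Lambda_{i_0}-N_{\tau_0,0}$ is as small in the Lipschitz norm as Step 3 requires.

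\emph{Step 3: Moving the front.} For $i\ge i_0$ use Lemma \ref{l:ctrl}, and set $\lambda_{i+1}=\lambda_i+\eta v_i$. To make the choice continuous, average the finitely many densities with weights proportional to $(2\delta-\|g-G\|)_+$. Do the same in Step 2. These weights depend continuously on $\Lambda_i\in C^0$, which gives (4). By \eqref{pi}, $\|g_i+e_i-G_i\|\le3\delta$. By \eqref{v}, the bound on $\lambda_i$ is preserved. In the rest of this step constants are absolute.

Assume admissibility below the index $j$. For $t\le t'$ with $\xi_j(t)\ge3$, consider
$$\mathcal D_i=\pr_t\Lambda_i(t')-\pr_t\Lambda_i(t)+\int_t^{t'}(\pr_t\Lambda_i)^2,\qquad i_0\le i\le j.$$
On this range $\pr_t(\Lambda_{i+1}-\Lambda_i)=\eta\Omega_iH_i$, where $H_i$ is bounded and has oscillation at most $3\delta\xi_i(t)^{-1/20}$. The part of $\mathcal D_{i+1}-\mathcal D_i$ that is linear in $H_i$ vanishes when $H_i$ is constant. Also $|\mathcal D_{i_0}|\le\delta$ by Step 2. Therefore
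$$|\mathcal D_j|\lesssim\delta+\delta\sum_{i_0\le i<j}\eta s_i^2\xi_i(t)^{-41/20}\lesssim\delta s_j^2\xi_j(t)^{-21/20}.$$
For the last inequality use $\xi_i=s_i(\tau-s_i)/\tau$. The indices with $s_i\le s_j/2$ contribute $O(s_j^{19/20})$ to the sum, which is acceptable because $\xi_j\le s_j$.

In the variables of the front $s_j$, this says that on $[\xi,2\xi]$ the function $y'$ differs by $O(\delta\xi^{-21/20})$ from $A=y'(\xi)-\int_\xi^{\,\cdot}(y')^2$. We know from the previous index that $y'\approx1/\xi$. Since $(1/A)'=(y'/A)^2$, the function $1/y'-\xi$ varies by $O(\delta\xi^{19/20})$ on this interval. Let $d_j=\max(|w_j(3)|,|w_j(4)|)$. Then $\int_3^4y'=\log\frac43+O(d_j)$, and summing over dyadic intervals gives
\begin{equation}\label{far}
|w_j'|\le C(d_j+\delta)\xi^{-21/20}\qquad(\xi\ge3).
\end{equation}

By \eqref{dN}, for $\xi\le5$ and together with one derivative,
\begin{equation}\label{dw}
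w_{i+1}-w_i=\eta(G-G_0)+O(\eta\delta\br\xi^{-2}).
\end{equation}
The points $\xi_{i+1}=3,4$ lie $O(\eta)$ to the right of $\xi_i=3,4$. Hence $d_{i+1}\le(1-M_0\eta)d_i+C\eta(d_i+\delta)$, with $C$ independent of $M_0$. Taking $M_0=2C$ preserves $d_i\le\delta$. It follows that $G-G_0=O(\delta)$ in $C^1$ on $\xi\le5$; recall that it vanishes for $\xi\le2$.

Now fix $t$. Once $\xi_i(t)\le5$, it decreases by at least $\eta/2$ at each step. Summing \eqref{dw} and using \eqref{far}, we get $|w_j|+|w_j'|\le C\delta$ for $\xi\le5$. Since $C\delta\le\eps^{7/6}$, the index $j$ is admissible.

Property (1) follows from Lemma \ref{l:res} and the bound $\int_{\tau\ge s_i}\Omega_i\,dt\lesssim1$. Summing \eqref{red} gives (3).
\end{proof}

\section{Elliptic Estimates}\label{s:ell}

\begin{lemma}\label{l:ell}
Let $W$ be slow. Let $0<\inf\rho\le\rho\le\rho_0$ with $\rho_0$ small, and $|R\rho'|+|R^2\rho''|\le\rho$. If $|q|_{\cY,W}\le1$, then, with absolute constants,
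$$|\nabla^2\psi|_{\cY,W}\lesssim1,\qquad \rho^n(|\pr^n\chi|+|\pr^nb|)\lesssim WM_nn^{-\gamma/2}\quad(n\ge1).$$
Also $|\chi+b|$, and the oscillation of $b$ on a dyadic shell, are $O(W)$. Finally, $|X\pr^n\chi|\le C_{n,\rho}W\,r/|z|$.
\end{lemma}
\begin{proof}
\emph{Step 1: Second derivatives.} Put $\varphi_n=z\pr^n\chi=X^{n_1}(Y-1)^{n_2}\psi$. Let $A_n$ be the largest of the numbers $\|\rho^m\pr^m\nabla^2\psi/W\|_\cY/M_m$ with $m\le n$. In this step we call a term \emph{negligible} if, after division by $W$, its $\cY$ norm is $O(\rho_0A_{n-1}M_n)$.

Each component of $\nabla^2\varphi_n$ is $(X+c_1)^{n_1}(Y+c_2)^{n_2}$ applied to that component of $\nabla^2\psi$, with $|c_1|,|c_2|\le2$. Since $\sum_{m\ge1}\binom nm(2\rho_0)^mM_{n-m}\lesssim\rho_0M_n$, the difference $\rho^n(\nabla^2\varphi_n-\pr^n\nabla^2\psi)$ is negligible.

Next, $|\nabla\varphi_n|\lesssim R|\nabla^2\varphi_{n-1}|+|\nabla_h\varphi_{n-1}|$ and $|\varphi_n|\le R|\nabla\varphi_{n-1}|+|\varphi_{n-1}|$. Both $\varphi_m$ and $\nabla_h\varphi_m$ have mean zero on spheres. Apply the Poincar\'e inequality on each sphere, with the $A_p$ weight $|z|^{(1-\gamma)p}$ \cite{FKS}. It shows that
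\begin{equation}\label{neg}
n\rho^n|\nabla\varphi_n|/R+n^2\rho^n|\varphi_n|/R^2
\end{equation}
is negligible, because $nM_{n-1}+n^2M_{n-2}\lesssim M_n$. Hence $\nabla^2(\rho^n\varphi_n)-\rho^n\pr^n\nabla^2\psi$ is negligible, and so is its trace $\Delta(\rho^n\varphi_n)+\rho^n\pr^nq$. Boundedness of $\nabla^2\Delta^{-1}$ gives $A_n\lesssim1+\rho_0A_{n-1}$. Thus $A_n\lesssim1$.

\emph{Step 2: H\"older bounds.} Rescale a shell to $R\approx1$. By H\"older's inequality, the integral of $|f|$ over a ball of radius $d$ is $O(d^{4+\gamma-5/p}\|f\|_\cY)$, and $\gamma-5/p=\gamma/2$. By Morrey's lemma and \eqref{neg}, $\rho^n\nabla\varphi_n$ has $C^{\gamma/2}$ norm $O(WM_n)$ for $n\ge1$. For $n=0$ the same holds for the seminorm. Now $\pr^nb=-\pr_z\varphi_n$ and $\pr^n\chi=\varphi_n/z$, with $\varphi_n$ odd. So $\rho^n\pr^nb$ and $\rho^n\pr^n\chi$ obey the same bounds. This gives the claims about $\chi+b$ and the oscillation. The last claim follows from $X\pr^n\chi=(r/z)\pr_r\varphi_n$.

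\emph{Step 3: The gain.} Let $F_n$ be $\rho^n\pr^nb$ or $\rho^n\pr^n\chi$, with $n\ge1$. Compare the next derivative with a difference quotient along the flow of $X$ or $Y$, with step $h\le1/n$. Along this step $\rho^n$ changes by a factor $1+O(nh)$, so
$$\Big\|\frac{F_{n+1}}W\Big\|_\infty\lesssim h^{\gamma/2-1}M_n+h^{\gamma/2}M_{n+1}+\rho_0n\Big\|\frac{F_n}W\Big\|_\infty+nh\Big\|\frac{F_{n+1}}W\Big\|_\infty.$$
Take $h=cn^{-1-\gamma/4}$ with $c$ small, and induct on $n$.
\end{proof}

\begin{lemma}\label{l:axis}
Let $q$ be as in Lemma \ref{l:ell}, with $q$ and $Yq$ locally bounded in $\{z\ne0\}$. If $|zXq|\le V\,(r/|z|)^{1/5}$ with $V$ slow, then $|z(\pr_zb-q)|\lesssim V$ on the axis.
\end{lemma}
\begin{proof}
We have $\pr_zb-q=\Delta_h\psi$. Use the Green function of $\{z>0\}$ and integrate by parts once in $x_h$. At $x=(0,z)$ this gives
$$|\Delta_h\psi|\lesssim\int_{z'>0}\frac{zz'|Xq(x')|}{|x-x'|^5(z+R')^2}\,dx'\lesssim\frac{V(z)}z.\qedhere$$
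\end{proof}

\section{Transport Estimates}\label{s:tr}

From now on constants may depend on $\eps$ and $\tau_0$. The front passes the radius $R$ at the time
$$\tau_R=\tau_0+\eta(\log(1/R)-i_0)_+,$$
where we smooth the corner over a unit range of $\log R$. We now let $\xi=\tau_R^2t+\tau_R$. The \emph{core} is $\{\xi<0\}=\{\tau<\tau_R\}$. Define
$$K=\frac{\min(\tau,\tau_R)^2}{(1+\xi_+)^2},\qquad \kappa=\frac{\tau_R^2}{\br\xi^{1+\gamma}},\qquad Q=e^{(\tau-\tau_R)_-},\qquad \Xi=\int_{-\infty}^\xi\frac{d\xi'}{\br{\xi'}^{1+\gamma}},$$
$$\rho=\rho_0e^{-\Xi},\qquad W=K(1+\xi_+)^{1/10}Q^Me^{M\Xi}\br R^{-\gamma}.$$
Here $K$ is the expected size of $\Omega$, and $\kappa$ is the rate at which we spend Gevrey radius.

Since $\pr\xi/\pr\tau_R=2\xi/\tau_R-1$, the logarithms of $\br\xi$, $K$, $\kappa$, $Q$ and $\rho$ have slope $O(\eta)$ in $\log R$. So all weights below are slow, and Lemma \ref{l:ell} applies. We will often use
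\begin{equation}\label{slack}
K\br\xi^{9/10}Q^{\eps/10}\lesssim\kappa.
\end{equation}

We consider operators \eqref{D} for which
\begin{equation}\label{H}
\begin{gathered}
b=\frac{\tau_R^2}{1+\xi}+O(\kappa)\quad(\xi\ge0),\qquad b=\pr_t\Lambda_\infty+O(\kappa)\quad(\xi<0),\\
\rho^n(|\pr^n\chi|+|\pr^nb|)\le\eta^{1/2}\kappa M_nn^{-\gamma/2}\quad(n\ge1),
\end{gathered}
\end{equation}
with implicit constants independent of $M$ and $\rho_0$. Then $a=-2b+O(\kappa)$ and
$$D\xi=\tau_R^2\big(1+O(\eta/(1+\xi_+))\big).$$
In the core, $|b|+\kappa\lesssim\tau^2$ and $D(\tau-\tau_R)=\tau^2(1+O(\eta))$. Along a trajectory, $\tau_R$ therefore changes by at most a factor $2$, and the integrals of $\kappa$ and of $2b+D\log K$ are bounded. Hence
\begin{equation}\label{inv}
\mathfrak a:=\frac r{|z|}\Big(\frac K{\tau_R^2}\Big)^{3/2}\quad\text{changes by at most a bounded factor along trajectories.}
\end{equation}

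\begin{lemma}\label{l:tr}
Assume \eqref{H}, and let $M$ be large. Suppose that $f(t_0)=0$, and that $Df$ or $(D-Xb)f$ equals $S_1+S_2$, where
$$|S_1|_{\cY,KW}\le A_1,\qquad \|\rho^n\pr^nS_2/(\kappa W)\|_\cY\le A_2(n+1)M_n.$$
Then $|f|_{\cY,W}\le C(A_1/M+A_2)$, with $C$ independent of $M$ and $\rho_0$. The same holds for $D+2b$, with $\cY$, $M_n$, $W$ replaced by $L^\infty$, $M_n(n+1)^{-\gamma/4}$, $\br\xi^\gamma W$.
\end{lemma}
\begin{proof}
Let $f_n=m\,\pr^nf$ with $m=\rho^nr^{2/p}w_\varrho$. We claim that
$$-D\log m\ge d_n:=c\big(M(K+\kappa)+n\kappa\big).$$
The factors $\rho^n$ and $e^{-M\Xi}$ contribute at least $(n+M)\kappa/2$. In the core, $Q^{-M}$ contributes at least $MK/2$, and everything else is $O(K)$. Outside the core, put $\mu=\tau_R^2/(1+\xi)$. The factor $|z|$ contributes $2\mu$, and $K^{-1}(1+\xi)^{-1/10}$ contributes $-1.9\mu$. Everything else is at most $20\gamma\mu+C\kappa$, and $K\lesssim\kappa$ there. This proves the claim.

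Let $S=D\pr^nf$, $A=\sup_t\|\rho^nS/(d_nW)\|_\cY$ and $N_\varrho=\iint|f_n|^pr\,dr\,dz$. Young's inequality gives
$$\frac{dN_\varrho}{dt}+\iint d_n|f_n|^pr\,dr\,dz\le\iint d_n\Big|\frac{mS}{d_n}\Big|^pr\,dr\,dz\lesssim d_n(\varrho)A^p.$$
The part of $N_\varrho$ coming from $|\log(R/\varrho)|\ge C$ is at most $\frac12\sup_{\varrho'}N_{\varrho'}$. On the remaining region, $d_n\ge d_n(\varrho)/2$. So the second term on the left is at least $\frac12d_n(\varrho)(N_\varrho-\frac12\sup_{\varrho'}N_{\varrho'})$. It follows that $\sup_{t,\varrho}N_\varrho\lesssim A^p$.

The terms $S_1,S_2$ contribute $O((A_1/M+A_2)M_n)$ to $A$. The rest of $S$ involves at most $n$ derivatives of $f$. By \eqref{H},
$$\rho^k(|\pr^ka|+|\pr^kXb|)\le C_{\rho_0}\eta^{1/2}\kappa M_kk^{1-\gamma/4}\qquad(k\ge1).$$
By Lemma \ref{l:prod}, this rest contributes at most $C_{\rho_0}\eta^{1/2}M_n$ times the norm of $f$ truncated at order $n$. That truncated norm is finite on compact time intervals by Gronwall's inequality, so the term can be absorbed.

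For $D+2b$, integrate along trajectories. The term $2b$ takes the place of the factor $|z|$.
\end{proof}

\section{Proof of Blow-Up}\label{s:proof}

The layers are chosen in response to the errors $\pi$, and the errors are produced by the layers. We close this loop by a fixed point argument. The constants in $\cO(\cdot)$ may depend on $M$, and $\rho_0$ is taken smaller than half of all the radii implicit in this notation.

\subsection{The approximate solution}
Fix $\pi$ satisfying \eqref{pi}. Let $(l_i,q_i)$ be the layer \eqref{layer} given by Proposition \ref{p:red}, with $\ell=e^{-i}$ and $\Omega_*=\Omega_{*,i}$. Write $\tilde x_i$ for its coordinates, $D_i=D_{\Lambda_i}$, $\chi_i=\chi[q_i]$ and $\zeta_i=e^{-|\tilde x_i|^2}$. With $S_i=Q_i|\tilde x_i|\br{\tilde x_i}^{-10}$, Proposition \ref{p:red}(1) gives the pointwise bounds
\begin{equation}\label{li}
l_i+2g_i\zeta_i=\cO(S_i),\qquad \chi_i+\zeta_i\pr_tg_i=\cO(\Omega_iS_i),\qquad zq_i,\ \Omega_iYl_i=\cO(\Omega_i|\tilde z_i|S_i).
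\end{equation}
Define
$$\chi^0=\eta\sum(\chi_i-\zeta_i\pr_te_i),\qquad \Omega^0=\eta^2\br R^{-4}\exp\Big(\eta\sum\big(l_i-2e_i(1+Y)\zeta_i\big)\Big),$$
$$J^0=\Omega^0\pr_z\Big(\eta\sum l_i-4\log\br R\Big),\qquad q^0=\eta\sum q_i,\qquad U^0=(\Omega^0,J^0,q^0).$$

Given $(t,x)$, let $j$ be the first index with $|\tilde x_j|\ge1$. From one index to the next, $\Omega_i$, $\Omega_{*,i}$ and $Q_i$ change by factors $1+O(\eta)$, and $|\tilde x_i|$ by a factor $e(1+O(\eta))$. Hence sums involving $S_i$ converge geometrically away from $i=j$.

For $R\lesssim1$ we have $|j-\log(1/R)|\lesssim1+|\log(\Omega_j/\Omega_{*,j})|\lesssim1+\log\br{\xi_j}$. It follows that $s_j=\tau_R+O(\eta(1+\log\br\xi))$, and then
$$\br{\xi_j}\approx\br\xi,\qquad \Omega_j\lesssim K,\qquad Q_j\lesssim Q^{0.75\eps}.$$
Summing \eqref{li} and using \eqref{red}, we obtain
\begin{equation}\label{U0}
\begin{gathered}
\chi^0=-\pr_t\Lambda_j+O(\eta KQ^{0.7\eps}),\qquad \Omega^0=\Omega_j\br R^{-4}\big(1+O(\eta Q^{0.7\eps})\big),\\
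\pr\chi^0,\ \pr\Omega^0,\ J^0,\ q^0=\cO\big(\eta K(1+\xi_+)^{3\gamma}Q^{0.7\eps}\big).
\end{gathered}
\end{equation}
For the $\cY$ norms we used $(R/|z|)^\gamma|\tilde z_i|\lesssim(\Omega_{*,i}/\Omega_i)^{3\gamma/2}|\tilde x_i|$. Terms in which $\br R^{-4}$ is differentiated, or compared with $1$, carry a factor $\Omega^0\min(R^2,1)\lesssim\eta^2\min(R,R^{-4})$. They are smaller than required, here and in the next subsection, since $R\lesssim e^{-(\tau_R-\tau_0)/\eta}$ for $R\le1$.

Next we separate off the strain that a remainder exerts on smaller scales. Let $Z_i=e^{-i}$ for $\tau\le s_i$, and $Z_i=e^{-i}\Omega_i/\Omega_{*,i}$ afterwards. For odd $f$ put $\beta_0[f]=0$ and $\beta_i[f]=b[f]|_{r=0,z=Z_i}$ for $i\ge1$. With $\zeta_{-1}=1$, define
$$\chi^\flat[f]=\chi[f]+\sum_{i\ge0}\zeta_i(\beta_{i+1}-\beta_i)=\sum_{i\ge0}(\zeta_{i-1}-\zeta_i)(\chi[f]+\beta_i).$$
Let $b^\flat,a^\flat$ be given by \eqref{D}. In the last sum, $Z_i$ is $O(1+|i-j|+\log\br\xi)$ shells away from $x$ when $R\lesssim1$. So if $\log(\br R^\gamma V)$ has slope $O(M\eta)$ in $\log R$, Lemma \ref{l:ell} gives
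\begin{equation}\label{flat}
\rho^n(|\pr^n\chi^\flat[f]|+|\pr^nb^\flat[f]|)\lesssim\br\xi^\gamma VM_n(n+1)^{-\gamma/2}|f|_{\cY,V}\qquad(n\ge0).
\end{equation}

Put $\chi^\sharp[q]=\chi^0+\chi^\flat[q-q^0]$, and let $D$, $b^\sharp$, $a^\sharp$ be associated with it by \eqref{D}. The \emph{modified system} is
\begin{equation}\label{mod}
D\Omega=-2b^\sharp\Omega,\qquad DJ=(Xb^\sharp)J-(2\Omega+X\Omega)\pr_zb[q],\qquad Dq=2\Omega J.
\end{equation}
It coincides with \eqref{sys} provided that
\begin{equation}\label{match}
\eta\,\pr_te_i=(\beta_{i+1}-\beta_i)[q-q^0]\qquad\text{for all }i.
\end{equation}

\subsection{Correction in the core}\label{ss:corr}

\begin{lemma}\label{l:app}
There is $U^1=(\Omega^1,J^1,q^1)$, equal to $U^0$ at $t_0$ and outside the core, such that $U^1-U^0=\cO(\eta^2KQ^{1.3\eps})$ and the residual of $U^1$ in \eqref{mod} is $\cO(\eta^2KW)$.
\end{lemma}
\begin{proof}
Say that a residual has \emph{order} $\theta$ if it is
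$$\cO\big(\eta^2K^2(1+\xi_+)^{1/10}Q^\theta\br R^{-\gamma}\big).$$
By \eqref{lin} and $D_i\zeta_i=D_iY\zeta_i=0$, the terms linear in the layers cancel from the residual of $U^0$. For instance, the residual of the first equation is
$$\Omega^0\Big(\eta\sum(D-D_i)\big(l_i-2e_i(1+Y)\zeta_i\big)-4D\log\br R\Big).$$
For the second, write $J^0=\Omega^0H$ and use $D_i\pr_zl_i=2\pr_t\Lambda_i\,\pr_zl_i-2\pr_zb[q_i]$. Apart from the terms due to $\br R^{-4}$, each term of the three residuals is $\eta$ times a localized function from layer $i$, multiplied by one of
$$\chi^0+\pr_t\Lambda_i,\qquad \br R^4\Omega^0-\Omega_i,\qquad\text{or a derivative of $\chi^0$ or $\Omega^0$}.$$
By \eqref{red} and \eqref{U0}, each of these supplies a second factor $\eta Q^{0.7\eps}$, up to $(1+|i-j|)e^{C\eta|i-j|}$. So the residual of $U^0$ has order $1.4\eps$.

Suppose that the current residual $\mathcal R$ has order $\theta\in[1.4\eps,M]$. Let $\varpi$ be a Gevrey function of $\tau-\tau_R$, equal to $1$ below $-2$ and to $0$ above $-1$. Write $D_\infty$ and $\Omega_\infty$ for the linear flow with history $\Lambda_\infty$. With zero data, solve
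\begin{gather*}
D_\infty c_J+2\Omega_\infty\pr_zb[c_q]=-\varpi\mathcal R_J,\qquad D_\infty c_q-2\Omega_\infty c_J=-\varpi\mathcal R_q,\\
(D_\infty+2\pr_t\Lambda_\infty)c_\Omega=-2\Omega_\infty b^\flat[\varpi c_q]-\varpi\mathcal R_\Omega.
\end{gather*}

The propagator of the first line, from $\tau'$ to $\tau$, is an anisotropic dilation by factors $O((\tau/\tau')^2)$ composed with a Fourier multiplier. The symbol is the propagator of \eqref{K}, viewed as a function of $\sigma$. Commuting it with $X$ or $Y$ applies $\pm2\sigma\pr_\sigma$ to it. By Lemma \ref{l:res}(1) and Cauchy's estimates, the $n$-fold commutators are smooth $0$-homogeneous multipliers with norms at most
$$C^{n+1}n!\,(\tau/\tau')^Ce^{1.2\eps(\tau-\tau')}.$$
Since $\theta>1.2\eps$ and $\tau/\tau'\le1+\tau-\tau'$, Duhamel's formula gives $c_J,c_q=\cO(\eta^2\tau^2e^{\theta(\tau-\tau_R)})$ everywhere. By \eqref{flat} and integration along trajectories, $c_\Omega$ obeys the same bound with $\theta-0.1\eps$ in place of $\theta$.

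Add $\varpi c$ to the approximation. Where $\varpi\ne1$ we have $Q\approx1$, and the new residual has every order there, by Lemma \ref{l:ell} and \eqref{flat}. Where $\varpi=1$, two kinds of terms remain.
\begin{itemize}
\item The term $2\Omega_\infty\pr_zb[(1-\varpi)c_q]$ has order $M+1$, because $(1-\varpi)c_q=\cO(\eta^2\tau^2e^{(M+1)(\tau-\tau_R)})$ everywhere.
\item The other terms are products of $\varpi c$, or of its velocity, with the difference between the approximation and the linear flow. That difference has a factor $Q^{0.7\eps}$, by \eqref{U0} and Proposition \ref{p:red}(3).
\end{itemize}
The order thus increases by at least $\eps/2$, and finitely many steps reach $M$.
\end{proof}

\subsection{The equations for the error terms}
Let $\mathcal K$ be the set of pairs $(\pi,f)$, where $\pi$ satisfies \eqref{pi}, and $f$ is odd, measurable in time, and satisfies $|f|_{\cY,W}\le\eta^{1.9}$.

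Given such a pair, put $q=q^1+f$. Then $\chi^\sharp[q]$ satisfies \eqref{H}, by admissibility, Proposition \ref{p:red}(3), \eqref{U0}, \eqref{flat} and \eqref{slack}. Keeping $\chi^\sharp[q]$ and $b[q]$ fixed, solve the three linear transport equations \eqref{mod} in order, with data $U^0(t_0)$. Denote the solution by
$$(\Omega,J,\hat q)=U^1+(\tilde\Omega,\tilde J,\hat f).$$
Let $\mathcal R$ be the residual of $U^1$, and put $\mathcal T=b^\flat[f]X+a^\flat[f]Y$. Then
\begin{align*}
(D+2b^\sharp)\tilde\Omega&=\underline{-2\Omega^1b^\flat[f]-\mathcal R_\Omega}-\mathcal T\Omega^1,\\
(D-Xb^\sharp)\tilde J&=\underline{-2\Omega^1\pr_zb[f]-\mathcal R_J}-\mathcal TJ^1+J^1Xb^\flat[f]-X\Omega^1\pr_zb[f]-(2\tilde\Omega+X\tilde\Omega)\pr_zb[q],\\
D\hat f&=\underline{2\Omega^1\tilde J-\mathcal R_q}-\mathcal Tq^1+2\tilde\Omega J.
\end{align*}

We apply Lemma \ref{l:tr} to these equations in order, with the underlined terms as $S_1$. We have $|\Omega^1|_{\infty,K}\le C$ with $C$ independent of $M$. By Lemma \ref{l:ell}, \eqref{flat} and Lemma \ref{l:app}, $A_1\le C\eta^{1.9}$.

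Each remaining term is a product of two factors. One is an error term, of size $C_{\rho_0}\eta^{1.9}\br\xi^\gamma W$. It loses at most one factor $n+1$, because $M_{n+1}(n+1)^{-\gamma/4}\lesssim(n+1)M_n$; the term $a^\flat[f]$ retains a further gain $(n+1)^{-\gamma/4}$ by \eqref{flat}. The other factor has size $C_{M,\rho_0}\eta\kappa\br\xi^{-\gamma}$, by \eqref{U0} and \eqref{slack}. Lemma \ref{l:prod} gives $A_2\le C_{M,\rho_0}\eta^{2.9}$. Choosing $M$ large and then $\eta$ small, we conclude that
\begin{equation}\label{err}
|\tilde\Omega|_{\infty,\br\xi^\gamma W}+|\tilde J|_{\cY,W}+|\hat f|_{\cY,W}\le\eta^{1.9}.
\end{equation}

\subsection{The strain generated by the error terms}
In view of \eqref{match}, define $\hat\pi_i=(\beta_{i+1}-\beta_i)[\hat q-q^0]/(\eta\Omega_i)$, omitting $\Omega_i$ when $i<i_0$.

\begin{lemma}\label{l:pi}
The sequence $\hat\pi$ satisfies \eqref{pi}.
\end{lemma}
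\begin{proof}
By \eqref{err} and Lemmas \ref{l:ell} and \ref{l:app},
\begin{equation}\label{p1}
|\hat\pi_i|\lesssim\eta^{0.9}Q_i(1+(\xi_i)_+)^{1/10}.
\end{equation}
This suffices when $i<i_0$ or $\xi_i\le2$. For $i\ge i_0$ we will show that
\begin{equation}\label{p2}
\osc_{\xi_i\ge\xi}\hat\pi_i\lesssim\eta^{-1}\xi^{-3/5}\qquad(\xi\ge1).
\end{equation}
Use \eqref{p1} for $\xi_i\le\eta^{-5/2}$ and \eqref{p2} beyond. This bounds the oscillation by $C\eta^{3/8}\xi^{-1/20}$, and the lemma follows.

Call $F$ \emph{tame of size} $S$ if $|\pr^nF|\le C_nS$ and $|X\pr^nF|\le C_nS\,\mathfrak a^{1/5}$ for every $n$. The derivatives of $\chi^\sharp[q]$ and $\chi[q]$ are $O(K\br\xi^{1/9}Q^{0.7\eps})$. Those that contain an $X$ gain a factor $\min(1,r/|z|)$, by Lemma \ref{l:ell} and the form of $\zeta_i$. Since
$$K\br\xi^{1/9}Q^{0.7\eps}(\tau_R^2/K)^{3/10}\lesssim\kappa Q^{\eps/2},$$
all these derivatives are tame of size $\kappa Q^{\eps/2}$. Those that contain an $X$ are themselves $O(\kappa Q^{\eps/2}\mathfrak a^{1/5})$.

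Put $L=\log\Omega$, $F_1=zJ/\Omega$ and $F_2=z\hat q/\Omega$. Then
\begin{gather*}
DL=-2b^\sharp,\qquad DF_1=(a^\sharp+2b^\sharp+Xb^\sharp)F_1-(2+XL)Yb[q],\\
DF_2=(a^\sharp+2b^\sharp)F_2+2\Omega F_1.
\end{gather*}
Along trajectories $\Omega/K$ and $\mathfrak a$ change by bounded factors, $Q$ is nondecreasing, and $\int(\kappa+K)Q^{\eps/2}dt\lesssim Q^{\eps/2}$. In particular $\Omega\lesssim K$.

At $t_0$ the functions $XL$, $YL$, $F_1$, $F_2$ are tame of size $Q^{\eps/2}$. Differentiate the equations and apply Gronwall's inequality, by induction on the order. If the derivative contains an $X$, then every resulting term has an $X$ on a coefficient or on an unknown. By \eqref{inv}, the four functions remain tame of size $Q^{\eps/2}$. Therefore $F=\hat q$ satisfies
$$|zF|+|zYF|\lesssim K,\qquad |zDF|\lesssim K^2\br\xi^{1/9},\qquad |zXF|\lesssim K(1+\xi_+)^{-3/5}(r/|z|)^{1/5}.$$
The same bounds hold for $q^0$ by \eqref{layer} and \eqref{lin}, and hence for $F=\hat q-q^0$.

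For $\xi_i\ge1$, Lemma \ref{l:axis} now gives
$$\eta\hat\pi_i=-\frac1{\Omega_i}\int_{Z_{i+1}}^{Z_i}\pr_zb[F]\big|_{r=0}\,dz=-\frac{e^{-i}}{\Omega_{*,i}}\int_{Z_{i+1}/Z_i}^1F(t,0,Z_i\tilde z)\,d\tilde z+O(\xi_i^{-3/5}).$$
On this segment $j=i+O(1)$. So the time derivative of the integrand is $D_iF=DF+O(K\xi_i^{1/9})YF$. Also $\pr_t(Z_{i+1}/Z_i)=O(K)$. The first term on the right thus has time derivative $O(s_i^2\xi_i^{-17/9})$. This proves \eqref{p2}.
\end{proof}

\subsection{Closing the argument}\label{ss:end}

\begin{proof}[Proof of Theorem A]
\emph{(i) The fixed point.} By \eqref{err} and Lemma \ref{l:pi}, the map $(\pi,f)\mapsto(\hat\pi,\hat f)$ sends $\mathcal K$ into itself. Give each $\pi_i$ the weak-$*$ topology and $f$ the topology of distributions. Then $\mathcal K$ is convex, compact and metrizable.

The map is continuous. Indeed, along a convergent sequence the histories and layers converge locally uniformly, by Proposition \ref{p:red}(4). So do the correctors away from the axis and the plane $z=0$, since they are time integrals. The coefficients and sources in \eqref{mod} converge weakly in time. On compact subsets of $\{t<0,\ r>0,\ z>0\}$ they are bounded with all their spatial derivatives, and trajectories through such a set stay in another one. The solutions are therefore precompact there, and any limit solves the limiting transport equations, whose solution is unique. The uniform weighted bounds allow us to pass to the limit in each $\beta_i$.

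By the Schauder--Tychonoff theorem there is a fixed point. For it, $\hat q=q$ and \eqref{match} holds, so $(\Omega,J,q)$ solves \eqref{sys}. Moreover $J=\pr_z\Omega$, since both solve the same transport equation with the same datum.

\emph{(ii) Bounds on the vorticity.} Fix $t_1<0$ and $\delta_1>0$. Consider a trajectory that ends at a time $t\le t_1$, or at a point with $R\ge\delta_1$. Along it $\min(\tau,\tau_R)$ is bounded. Hence $\chi$ and its $X,Y$ derivatives are bounded, and $R$ and $\Omega$ change by bounded factors. Also $|X\Omega|\lesssim\Omega$, by the proof of Lemma \ref{l:pi}.

We have $|\pr_zb|\le|q|+C/R$. For $|z|\ge r$ this follows from $\pr_zb=Yb/z$, and for $|z|\le r$ from $\pr_zb=q+zr^{-2}(X^2+2X)\chi$. Gronwall's inequality in \eqref{sys} then propagates the initial bound $R(|J|+|q|)\lesssim\Omega$. Consequently
$$\omega=-rJe_r+rqe_\theta+(2\Omega+X\Omega)e_z=O(\br R^{-4}),$$
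both on $\{t\le t_1\}$ and on $\{R\ge\delta_1\}$.

The field $u=rbe_r+r\Omega e_\theta+zae_z$ is the Biot--Savart field of $\omega$, so it has finite energy. The vorticity equation holds off the axis and the plane. It holds across them in the sense of distributions, because $\omega$ is bounded, $u^r=O(r)$ and $u^z=O(|z|)$. Thus $u$ solves \eqref{E} on $[t_0,0)$.

\emph{(iii) The datum.} At $t_0$ we have $q=\eta\sum q_i$ and $\Omega=\eta^2\br R^{-4}\exp(\eta\sum l_i)$. For $i\ge i_0$, layer $i$ is a Schwartz function at scale $e^{-i}$. Its amplitude is $O(e^{-0.8\eps\eta(i-i_0)})$, and its aspect ratio is polynomial in $i$. Put $\alpha=\eps\eta/4$. Summing over $i$ gives
$$|\nabla^m(\omega_0-\omega_0(0))|\le C_mR^{2\alpha-m}\quad(R\le1),\qquad |\nabla^m\omega_0|\le C_mR^{-4}\quad(R\ge1).$$
Hence $u_0\in H^{5/2+\alpha}\cap C^\infty(\R^3\setminus\{0\})$. By the usual $L^2$ estimate for the difference, $u$ agrees with the $H^{5/2+\alpha}$ solution as long as that solution exists. By (ii) and the Beale--Kato--Majda criterion, it exists on all of $[t_0,0)$.

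\emph{(iv) The singularity.} At $t_0$ we have $\Omega(t_0,0)=e^{-2\Lambda_\infty(t_0)}$. Letting $R\to0$ in \eqref{H} gives $b(t,0)=\pr_t\Lambda_\infty$. Therefore
$$\omega(t,0)=2e^{-2\Lambda_\infty(t)}e_z=2t^{-2}e^{O(\eps)}e_z,$$
by Proposition \ref{p:red}(3). Translating time, with $T=|t_0|$, completes the proof.
\end{proof}

\section{Further Questions}

Can the datum in Theorem A be taken in $C^\infty(\R^3)$? In our construction the core turns through an angle of order $\eta$ while the front crosses one scale, and this is what limits $\alpha$. To reach smooth data by the same resonance, the core would have to turn an unbounded number of times per scale. It would then have to be held by a slender vortex that stays stable for many rotations, and the estimates of Section \ref{s:tr} do not cover that regime.

\end{document}
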